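\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\real}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\nb}{\nabla}
\newcommand{\wto}{\rightharpoonup}

\begin{document}

\title{Existence and Nonlinear Stability of Rotating Stars with Arbitrary Distributions of Entropy and Angular Momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}
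\maketitle

\begin{abstract}
We describe a gaseous star by the Euler-Poisson system with pressure $p=Ke^s\rho^\g$ and variable entropy $s$. In a smooth axisymmetric flow, the joint distribution of entropy and specific angular momentum is conserved. For $\g>4/3$ we prove that every compactly supported distribution with angular momentum of one sign is realized by a steady rotating star of least energy. The distribution need not be smooth or close to that of a non-rotating star. The set of minimizers is nonlinearly stable under axisymmetric perturbations for as long as the perturbed flow exists, even if shocks form, and for a generic distribution it is a single star up to translation. For $6/5<\g<2$ and any rate of rotation, we also prove that the classical linear energy principle, together with a global form of the Solberg-H\o iland criterion, implies nonlinear stability. In particular, for $\g>4/3$ the baroclinic stars of Jang, Strauss and Wu are nonlinearly stable when they satisfy the Solberg-H\o iland criterion strictly, and linearly unstable when they violate it.
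\end{abstract}

\section{Introduction}

\subsection{Rotating Stars}
The two basic questions about rotating self-gravitating fluids are which equilibria exist and which of them are stable. For a gas of constant entropy, Auchmuty and Beals \cite{AB} answered the first by minimizing the energy with a prescribed distribution of angular momentum. Luo and Smoller \cite{LS} used the same principle to address the second. The angular velocity $\om$ of such a star depends only on the distance $r$ to the axis. Real stars are stratified, and their angular velocity depends on the height $z$ as well. They are \emph{baroclines} \cite{Tassoul}.

Baroclines were first constructed rigorously by Jang, Strauss and Wu \cite{JSW}. They prescribe a small angular velocity and a small entropy on the equatorial plane. That problem has no variational structure. Its solutions are obtained by perturbing a Lane-Emden star, and their stability is not considered.

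Here we prescribe instead the quantities that the motion conserves. This restores the variational structure and removes every smallness assumption. It also leads to a nonlinear stability theory, which covers both the minimizers and the stars of \cite{JSW}.

\subsection{Euler-Poisson Model and Ground States}
The density $\rho$, velocity $\vv$ and entropy $s$ of the gas satisfy
\begin{equation}\label{EP}
\begin{gathered}
\rho_t+\nb\cdot(\rho\vv)=0,\qquad (\rho\vv)_t+\nb\cdot(\rho\vv\otimes\vv)+\nb p=\rho\nb U,\\
(\rho s)_t+\nb\cdot(\rho s\vv)=0,\qquad U=\frac1{|\cdot|}*\rho,\qquad p=Ke^s\rho^\g .
\end{gathered}
\end{equation}
If there are shocks, the entropy equation becomes an inequality and conservation of energy takes its place. We normalize $K=(\g-1)/\g$ and write $x=(x_1,x_2,z)$. The specific angular momentum is $j=x_1v_2-x_2v_1=\om r^2$. We use the variables $S,V,q$ of \cite{JSW} and three more:
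\[
S=e^{s/\g},\quad w=\rho S,\quad V=w^{\g-1},\quad q=\frac1{\g-1},\quad \ell=\frac{j^2}2,\quad \sigma=\frac1{r^2}.
\]
Then $p=V^{q+1}/(q+1)$. A steady rotation $\vv=\om r\ee_\theta$ solves \eqref{EP} when
\begin{equation}\label{steady}
S\nb V+\ell\nb\sigma=\nb U\qquad\text{in }\Omega=\{\rho>0\}.
\end{equation}

A \emph{state} is an axisymmetric triple $u=(\rho,\vv,S)$ with $0\le\rho\in L^1\cap L^\g$, $S>0$, $\rho S\in L^\g$ and $\rho|\vv|^2\in L^1$. Its energy is
\[
E(u)=\int\Big(\frac12\rho|\vv|^2+\frac1\g w^\g\Big)dx-\frac12D(\rho),
\]
where $D(f,h)=\iint f(x)h(x')|x-x'|^{-1}dx\,dx'$ and $D(f)=D(f,f)$. Its \emph{distribution} $\nu_u$ is the image of the measure $\rho\,dx$ under the map $(S,j)$. Smooth axisymmetric flows transport $S$ and $j$, so they conserve $\nu_u$. A \emph{ground state} for $\nu$ is a minimizer of $E$ among all states with distribution $\nu$.

\begin{theorem}\label{thm: existence}
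Let $\g>\frac43$, and let $\nu$ be any nonzero finite measure with compact support in $(0,\infty)\times[0,\infty)$. Then $\nu$ has a ground state. After a vertical translation, every ground state has the following properties.
\begin{itemize}
\item It is a time independent weak solution of \eqref{EP} in $\real^3$, with bounded velocity $\vv=\om r\ee_\theta$.
\item It is even in $z$. The density is bounded, compactly supported and nonincreasing in $|z|$. The function $V$ is continuous, and is locally Lipschitz off the axis.
\item It satisfies the Solberg-H\o iland criterion, in the sense that for almost all $x,x'\in\Omega$,
\begin{equation}\label{monotone}
(S(x)-S(x'))(V(x)-V(x'))+(\ell(x)-\ell(x'))(\sigma(x)-\sigma(x'))\le0 .
\end{equation}
\item If $\nu$ is carried by an open set $O$ on which it has a smooth positive density, then the star is smooth on an open subset of $\Omega$ of full measure. If moreover $O$ is a rectangle $I_1\times I_2$, then $\om$ is not a function of $r$ alone.
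\end{itemize}
\end{theorem}

The range of $\g$ is optimal. For $\g\le4/3$, dilations show that a non-rotating gas of small mass has no ground state.

We turn to stability. A solution $u(t)$, $0\le t<T\le\infty$, which is a state at each time, is called \emph{admissible} if
\begin{enumerate}
\item[(A1)] $E(u(t))\le E(u(0))$;
\item[(A2)] $\int f\,d\nu_{u(t)}\ge\int f\,d\nu_{u(0)}$ for every bounded continuous $f(S,j)$ that is nondecreasing in $S$;
\item[(A3)] $t\mapsto\rho(t)$ is weakly continuous in $L^\g$.
\end{enumerate}
We use no other property of solutions. Classical solutions are admissible. So are piecewise smooth solutions with entropy-producing shocks, because $j$ is continuous across an axisymmetric shock. The distance between two states is
\[
d(u,u')=\|\rho-\rho'\|_{L^1}+\|\rho S-\rho'S'\|_{L^\g}+\|\sqrt\rho\,\vv-\sqrt{\rho'}\,\vv'\|_{L^2}.
\]
A set $\G$ of states is \emph{nonlinearly stable} if, for every compact $Y\subset(0,\infty)\times\real$ and every $\ep>0$, there is a $\delta>0$ with the following property. If $u(t)$ is admissible, $\nu_{u(0)}$ is supported in $Y$ and $d(u(0),\G)<\delta$, then $d(u(t),\G)<\ep$ for all $t\in[0,T)$. A single star is nonlinearly stable if the set of its vertical translates is. The perturbation is allowed to change the mass and the distribution.

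\begin{theorem}\label{thm: stability}
Let $\g>\frac43$.
\begin{enumerate}[(i)]
\item For every $\nu$ as in Theorem \ref{thm: existence}, the set of ground states is nonlinearly stable.
\item Let $Y_0\subset(0,\infty)\times[0,\infty)$ be a compact rectangle. For all $\nu$ in a dense $G_\delta$ subset of the nonnegative cone of $L^1(Y_0)$, the ground state is unique up to vertical translation.
\end{enumerate}
\end{theorem}

\subsection{The Solberg-H\o iland Criterion}
Next we ask when a given star, not necessarily a ground state, is stable. Let $\frac65<\g<2$. We call a solution of \eqref{steady} a \emph{regular star} if $V,S,\om$ extend to axisymmetric $C^1$ functions, even in $z$, on a closed ball $\overline B$ centered at the origin, with $S>0$, $\Omega=\{V>0\}\Subset B$ and
\begin{equation}\label{regular}
|V_z|+|S_z|+|\om_z|\le C|z|\ \text{ in }B,\qquad x\cdot\nb V<0\ \text{ in }\overline\Omega\setminus\{0\}.
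\end{equation}
For such a star $w=V_+^q$, where $V_+=\max(V,0)$ is extended by zero outside $B$.

The classical theory \cite{Fjortoft,LBO,Tassoul} involves two quadratic forms in a meridional displacement $\xi=\xi_r\ee_r+\xi_z\ee_z$. The first is the Solberg-H\o iland form
\[
H(\xi)=-(\xi\cdot\nb S)(\xi\cdot\nb V)-(\xi\cdot\nb\ell)(\xi\cdot\nb\sigma),
\]
defined at the points of $\Omega$ off the axis. It always vanishes on $\ee_z$ at the equator. So the strict form of the local Solberg-H\o iland criterion is
\begin{equation}\label{SHloc}
H(\xi)\ge c\,(\xi_r^2+z^2\xi_z^2)\qquad\text{for some }c>0 .
\end{equation}
We also need its version for finite displacements. Let $X=(r,z^2)$. The work needed to move a ring of gas adiabatically from $x'\in\Omega$ to $x\in\real^3$ is, per unit mass,
\[
g(x,x')=S(x')\big(V_+(x)-V(x')\big)+\ell(x')\big(\sigma(x)-\sigma(x')\big)-\big(U(x)-U(x')\big).
\]
We shall see that $g\ge0$ for every ground state. The strict global criterion is that, off the axis,
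\begin{equation}\label{SH}
g(x,x')\ge c\min\big(1,|X-X'|^2\big)\qquad\text{for some }c>0 .
\end{equation}
It implies \eqref{SHloc}. Lemma \ref{lem: local to global} gives simple conditions under which the two are equivalent.

The second form includes compression and self-gravity. Let $\X$ be the space of axisymmetric meridional fields in $C^1_c(\Omega)$, let $b=qV_+^{q-1}$, and set
\[
A(\xi)=\int_\Omega\Big(\frac{|\nb\cdot(w\xi)|^2}{b}+\rho H(\xi)\Big)dx,\qquad W(\xi)=A(\xi)-D\big(\nb\cdot(\rho\xi)\big).
\]
The form $W$ is closable and bounded below in $L^2(\rho\,dx)$, since its first term is closable and the others are bounded. The linearized equation for axisymmetric displacements is $\xi_{tt}+L\xi=0$, where $L$ is the associated self-adjoint operator. We call the star \emph{linearly unstable} if $W$ takes a negative value. By the spectral theorem, this equation then has exponentially growing solutions. When \eqref{SHloc} holds we define
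\[
\Lambda=\sup\Big\{\frac{D(\nb\cdot(\rho\xi))}{A(\xi)}:\ 0\ne\xi\in\X,\ \ \xi_r\text{ even and }\xi_z\text{ odd in }z\Big\}.
\]

\begin{theorem}\label{thm: criterion}
Let $\frac65<\g<2$ and consider a regular star.
\begin{enumerate}[(i)]
\item If \eqref{SH} holds and $\Lambda<1$, the star is nonlinearly stable.
\item If \eqref{SHloc} holds and $\Lambda>1$, or if $H$ takes a negative value, the star is linearly unstable.
\end{enumerate}
\end{theorem}

Part (ii) is the classical half of the energy principle and is included for comparison. The new statement is (i). {\it For a regular star satisfying \eqref{SH}, at any rate of rotation, linear stability implies nonlinear stability except possibly in the marginal case $\Lambda=1$.}

Finally we consider the stars of \cite{JSW}. They exist for $\frac65<\g<2$, $\g\ne\frac43$. They have angular velocity $\sqrt\kappa\,\om_0(r,z)$ and equatorial entropy $\mu s_0(r)$, where $\om_0\in C^{2,\beta}$ and $s_0\in C^{1,\beta}$ are given and $\kappa,\mu$ are small.

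\begin{theorem}\label{thm: JSW}
Assume $s_0\in C^2$, and let $\kappa+|\mu|$ be sufficiently small.
\begin{enumerate}[(i)]
\item If $\g>\frac43$ and the star of \cite{JSW} satisfies \eqref{SHloc}, it is nonlinearly stable.
\item If $\g<\frac43$, or if $H$ takes a negative value, it is linearly unstable.
\end{enumerate}
\end{theorem}

Remark \ref{rem: example} gives explicit conditions on $\om_0$ and $s_0$ that imply \eqref{SHloc}.

\subsection{Related Literature}
For a barotropic gas, non-perturbative rotating stars have been found by minimization \cite{AB,LS} and by continuation \cite{SW}. Their linear axisymmetric stability was characterized by Lin and Wang \cite{LW}. The nonlinear stability theorem of \cite{LS} and the finite-time estimates of \cite{CY} concern barotropic flows whose angular momentum stays tied to the mass inside cylinders, and in \cite{LS} uniqueness of the minimizer is a hypothesis. Nonlinear stability of non-rotating barotropic stars is due to Rein \cite{Rein} and to Lin, Wang and Zhu \cite{LWZ1}. For variable entropy, the linear stability of non-rotating stars is treated in \cite{LWZ2}. The minimization in \cite{Yuan} is restricted to functions that are constant on given ellipsoids and, as explained in \cite{JSW}, does not produce solutions of the full system. We know of no published existence theorem for \eqref{EP} with a prescribed joint distribution, and of no nonlinear stability theorem for baroclines.

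Several ideas used here come from elsewhere. The principle that a stable vortex minimizes energy under rearrangements preserving entropy and angular momentum goes back to Fj\o rtoft \cite{Fjortoft}. Yasutake, Fujisawa and Yamada \cite{YFY} used it to compute baroclinic stars numerically. The convexity in the coordinate $1/r^2$ and the link with optimal transport \cite{Brenier} were developed in meteorology \cite{SBN,CS,EMBC}, where gravity is a given external field. See also \cite{CM} for a compressible model. Self-gravity adds a concave term to the energy and makes the problem translation invariant, so that compactness and uniqueness are no longer automatic. We use concentration compactness \cite{Lions} and polarization \cite{BS}. Our passage from linear to nonlinear stability follows the general plan of \cite{LMR,LWZ1}, which is to prove local coercivity of the energy modulo translations.

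\subsection{Scope of the Stability Results}
As in \cite{Rein,LS}, our stability theorems are conditional. They control every admissible solution while it exists, with constants independent of $T$, but we do not construct global solutions. Nor do we claim that every weak solution satisfies (A2). The perturbations must be axisymmetric, since otherwise $j$ is not transported. The instability statements are linear only.

Throughout the paper, functions and measures on $\real^3$ are axisymmetric unless we say otherwise, and $\|\cdot\|_k$ is the $L^k$ norm.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reformulation}

A minimizing sequence may mix gas of different entropy and angular momentum on finer and finer scales. We therefore enlarge the class of states to allow mixtures, and show afterwards that minimizers are not mixed. In this section $\g>\frac65$.

\subsection{Mixed States}
Fix a rectangle $Y=[S_1,S_2]\times[-j_1,j_1]$ with $S_1>0$, large enough to contain the supports of all the prescribed and initial distributions. We call $y=(S,j)\in Y$ a \emph{label}. A \emph{mixed state} is a finite measure $P\ge0$ on $\real^3\times Y$, invariant under rotations about the axis, whose $x$-marginal has a density $\rho\in L^\g$, and for which $\int\ell\sigma\,dP<\infty$. We write $w$ for the density of the $x$-marginal of $SP$, so that $S_1\rho\le w\le S_2\rho$. Define
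\[
\K(P)=\int\ell\sigma\,dP+\frac1\g\int w^\g dx,\qquad \E(P)=\K(P)-\frac12D(\rho),\qquad I(\nu)=\inf_{\M(\nu)}\E ,
\]
where $\M(\nu)$ is the set of mixed states with $Y$-marginal $\nu$. A state $u$ with labels in $Y$ defines the mixed state $P_u=\rho(x)\,dx\,\delta_{(S(x),j(x))}\in\M(\nu_u)$.

We recall two standard facts. The Hardy-Littlewood-Sobolev inequality gives
\begin{equation}\label{HLS}
0\le D(f)\le C\|f\|_{6/5}^2\le C\|f\|_1^{2-2\theta}\|f\|_\g^{2\theta},\qquad\theta=\frac{\g}{6(\g-1)}<1 .
\end{equation}
Together with Rellich's theorem, it shows that
\begin{equation}\label{Dcompact}
f_n\wto f\text{ in }L^\g,\quad\lim_{R\to\infty}\limsup_{n\to\infty}\int_{|x|>R}|f_n|\,dx=0\quad\Longrightarrow\quad D(f_n-f)\to0 .
\end{equation}
Convergence of measures means convergence against bounded continuous functions, unless we say otherwise. If $P_n\to P$ and $\K(P_n)$ is bounded, then $\rho_n\wto\rho$ and $w_n\wto w$ in $L^\g$, and $D(\rho_n-\rho)\to0$. Each of the two terms of $\K$ is lower semicontinuous along such a sequence.

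\subsection{Change of Labels and Entropy Production}

\begin{lemma}\label{lem: relabel}
Let $\nu_n\to\nu$, and let $P_n\in\M(\nu_n)$ with $\K(P_n)$ bounded. There are $P_n'\in\M(\nu)$ such that $D(\rho_n'-\rho_n)\to0$ and $\E(P_n')\le\E(P_n)+o(1)$.
\end{lemma}

\begin{proof}
Partition $Y$ into small cells whose boundaries are $\nu$-null, and match $\nu_n$ with $\nu$ in each cell as far as possible. A diagonal argument gives measures $\Gamma_n$ on $Y\times Y$, with marginals at most $\nu_n$ and $\nu$ and with total mass tending to $\nu(Y)$, that are carried by $\{|y-y'|\le\delta_n\}$ with $\delta_n\to0$. Discard the pairs with $0<|j'|<\sqrt{\delta_n}$, whose mass tends to zero. On the remaining pairs, $S'\le(1+o(1))S$ and $|j'|\le(1+o(1))|j|$ uniformly.

Write $\Gamma_n=\nu_n(dy)k_n(y,dy')$, where $k_n(y,Y)\le1$, and replace the label $y$ in $P_n$ by $y'$ according to $k_n$. The part of $\nu$ that is now missing has mass $o(1)$. Spread it uniformly over a fixed solid torus away from the axis. The resulting $P_n'\in\M(\nu)$ satisfies $\K(P_n')\le\K(P_n)+o(1)$ and $\|\rho_n'-\rho_n\|_1\to0$. Now use \eqref{HLS}.
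\end{proof}

We say that a mixed state $P$ lies \emph{below} a state $u=(\rho,\vv,S)$ if it has density $\rho$ and is carried by $\{(x,S',j'):S'\le S(x),\ j'=j(x)\}$. In that case its function $w=w_P$ is at most $\rho S$, and
\begin{equation}\label{below}
E(u)=\E(P)+\frac12\int\rho(v_r^2+v_z^2)\,dx+\frac1\g\int\big((\rho S)^\g-w_P^\g\big)dx .
\end{equation}
The next lemma lets us remove the entropy that shocks have produced.

\begin{lemma}\label{lem: production}
If $u(t)$ is admissible and $\nu_{u(0)}$ is supported in $Y$, then for each $t$ some $P\in\M(\nu_{u(0)})$ lies below $u(t)$.
\end{lemma}

\begin{proof}
By (A2) with $f=\pm a(j)$, the distributions at times $0$ and $t$ have the same $j$-marginal. Next take $f=a(j)a'(S)$ with $a\ge0$ and $a'$ nondecreasing. It follows that, for almost every $j$, each quantile of the conditional law of $S$ is at least as large at time $t$ as at time $0$. Matching equal quantiles gives a probability kernel $k$ that carries $\nu_{u(t)}$ to $\nu_{u(0)}$, preserves $j$ and does not increase $S$. Take $P=\rho(x)\,dx\,k((S(x),j(x)),dy')$.
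\end{proof}

\begin{lemma}\label{lem: strong}
Let $u$ be a state with labels in $Y$ and $v_r=v_z=0$. Suppose that $P_n$ lies below $u_n$, that $\K(P_n)$ is bounded, that $P_n\to P_u$, and that $\limsup E(u_n)\le E(u)$. Then $d(u_n,u)\to0$.
\end{lemma}

\begin{proof}
Write $w_n=w_{P_n}$. By lower semicontinuity, both terms of $\K(P_n)$ converge to those of $\K(P_u)$, and the last two terms in \eqref{below} tend to zero. Hence $w_n\to w$ in $L^\g$, and by tightness in $L^1$. Since $(\rho_nS_n-w_n)^\g\le(\rho_nS_n)^\g-w_n^\g$, also $\rho_nS_n\to w$ in $L^\g$.

Extend $y(x)=(S(x),j(x))$ to a $Y$-valued function on $\real^3$, and choose continuous $Y$-valued functions $y_k\to y$ almost everywhere. Tightness and the $L^\g$ bound give $\sup_n\int\rho_n|y_k-y|\,dx\to0$ as $k\to\infty$. Testing $P_n\to P_u$ with $|y'-y_k(x)|$, we conclude that
\[
\int|y'-y(x)|\,dP_n(x,y')\to0 .
\]
The first component gives $\|w_n-S\rho_n\|_1\to0$, so $\rho_n\to\rho$ in $L^1$. The second then gives $\sqrt{\rho_n}\,j_n\to\sqrt\rho\,j$ in $L^2$. Finally $\sqrt{\rho_n}\,j_n/r\to\sqrt\rho\,j/r$ in $L^2$, because the norms converge.
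\end{proof}

Conversely, suppose that $d(u_n,u)\to0$ and that all labels lie in $Y$. Then $E(u_n)\to E(u)$ by \eqref{HLS}. Also $\nu_{u_n}\to\nu_u$, since along subsequences the labels converge almost everywhere on $\{\rho>0\}$.

\subsection{Main Theorem for Mixed States}

\begin{theorem}\label{thm: main}
Let $\g>\frac43$, and let $\nu\ne0$ be supported in $Y\cap\{j\ge0\}$.
\begin{enumerate}[(i)]
\item Every minimizer of $\E$ on $\M(\nu)$ is, after a vertical translation, of the form $P_u$ for a state $u$ with the properties listed in Theorem \ref{thm: existence}.
\item Let $\nu_n\to\nu$, $P_n\in\M(\nu_n)$ and $\limsup\E(P_n)\le I(\nu)$. Then $\K(P_n)$ is bounded, and after vertical translations a subsequence of $P_n$ converges to a minimizer on $\M(\nu)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm: existence} and Theorem \ref{thm: stability}(i)]
By (ii) with $\nu_n=\nu$, a minimizer exists, and by (i) it comes from a state. For every state $E(u)\ge\E(P_u)$, with equality exactly when $v_r=v_z=0$. So the ground states correspond to the minimizers on $\M(\nu)$, and Theorem \ref{thm: existence} follows.

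By Theorem \ref{thm: main} and Lemma \ref{lem: strong}, the set $\G$ of ground states is compact for $d$ modulo translations. If it were not stable, there would be admissible solutions $u_n$ and times $t_n$ such that $u_n(0)$ converges to a ground state while $d(u_n(t_n),\G)\ge\ep$. Then $\nu_{u_n(0)}\to\nu$ and $E(u_n(0))\to I(\nu)$. Lemma \ref{lem: production} gives $P_n\in\M(\nu_{u_n(0)})$ below $u_n(t_n)$, and
\[
\E(P_n)\le E(u_n(t_n))\le E(u_n(0)).
\]
By Theorem \ref{thm: main}, translates of a subsequence of $P_n$ converge to some $P_u$ with $u\in\G$. Lemma \ref{lem: strong} gives a contradiction.
\end{proof}

\subsection{Outline of Paper}
Section \ref{sec: structure} proves Theorem \ref{thm: main}(i). The Euler-Lagrange condition says that $V$ is a convex function of $(U,\sigma)$, and that mixing can occur only where this function is not differentiable. A reflection argument shows that $(U,\sigma)$ are coordinates in each hemisphere, and this excludes mixing. Section \ref{sec: convergence} proves Theorem \ref{thm: main}(ii) and Theorem \ref{thm: stability}(ii). Section \ref{sec: coercivity} proves Theorem \ref{thm: criterion}. The difficulty there is that a nearby state need not be a small displacement of the star, and that $H$ degenerates on the equator. Section \ref{sec: slow} proves Theorem \ref{thm: JSW}.

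%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Structure of Minimizers}\label{sec: structure}

In this section $\g$ and $\nu$ are as in Theorem \ref{thm: main}, and $P$ minimizes $\E$ on $\M(\nu)$. We put $M=\nu(Y)$, $V=w^{\g-1}$ and $U=|\cdot|^{-1}*\rho$. Note that $q<3$.

\subsection{The Euler-Lagrange Condition}
For $y=(S,j)\in(0,\infty)\times\real$, define the Bernoulli function and its infimum by
\[
\B(x,y)=SV(x)+\ell\sigma(x)-U(x),\qquad\lambda(y)=\operatorname*{ess\,inf}_{x\in\real^3}\B(x,y).
\]

\begin{lemma}\label{lem: EL}
For almost every $x$ we have $\B(x,y)\ge\lambda(y)$ for all $y$. Equality holds $P$-almost everywhere.
\end{lemma}

\begin{proof}
The inequality holds for all $y$ at each common Lebesgue point of $V$ and $U$ off the axis. For $P'\in\M(\nu)$, differentiating $\E((1-t)P+tP')$ at $t=0^+$ gives
\[
\int\B\,dP\le\int\B\,dP'.
\]
Let $\T$ be a solid torus away from the axis whose cross section is a disc with rational center and radius. Let $\B_\T(y)$ be the average of $\B(\cdot,y)$ over $\T$. Form $P'$ by taking the part of $P$ on which $\B(x,y)>\B_\T(y)$ and spreading it uniformly over $\T$, with the same labels. The last inequality shows that this part has zero mass. There are countably many $\T$, and $\inf_\T\B_\T=\lambda$ by Lebesgue's differentiation theorem. Hence $\B\le\lambda$ holds $P$-almost everywhere.
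\end{proof}

\begin{lemma}\label{lem: support}
The density $\rho$ is bounded and compactly supported, and $\ell\sigma$ is bounded $P$-almost everywhere.
\end{lemma}

\begin{proof}
Since $V\in L^{q+1}$, there are sets of positive measure on which $V$ and $\sigma$ are both arbitrarily small. Thus $\lambda\le0$, and
\[
SV+\ell\sigma\le U\qquad P\text{-almost everywhere}.
\]
In particular $\rho\le CU^q$. Now $U\in L^6$ because $\rho\in L^{6/5}$, and $6/q>2$. So $\rho\in L^1\cap L^2$. It follows that $U$ is bounded, is continuous and tends to zero at infinity. Hence $\rho$ and $\ell\sigma$ are bounded.

Suppose that $\lambda(S_2,j_1)=0$. Then $S_2V\ge U-j_1^2/(2r^2)$ almost everywhere. Since $U\ge M/(4|x|)$ for large $|x|$, this gives $w\ge c|x|^{-q}$ far out in the cone $r\ge|z|$. That is impossible, because $w\in L^1$ and $q<3$. Therefore $\lambda\le\lambda(S_2,j_1)<0$ on $Y$. By Lemma \ref{lem: EL}, $\rho$ vanishes outside the compact set $\{U\ge-\lambda(S_2,j_1)\}$.
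\end{proof}

In particular $U\in C^{1,\alpha}$ for every $\alpha<1$, and $\lambda$ is bounded.

\subsection{Equatorial Symmetry}
We translate $P$ so that $\int z\rho\,dx=0$.

\begin{lemma}\label{lem: symmetry}
The density $\rho$ is even in $z$, and $U_z<0$ for $z>0$.
\end{lemma}

\begin{proof}
Let $x^t$ be the mirror image of $x$ in the plane $z=t$, and put $o_t(x)=\rho(x)-\rho(x^t)$ for $z<t$. If $\rho_t^{e}$ is the even part of $\rho$ about this plane, then
\[
D(\rho)=D(\rho_t^{e})+\frac12\iint_{z,z'<t}\Big(\frac1{|x-x'|}-\frac1{|x^t-x'|}\Big)o_t(x)o_t(x')\,dx\,dx' .
\]
The kernel is positive. Exchange the gas at $x$ and $x^t$, with its labels, wherever $o_t(x)<0$. This preserves $\nu$, $\K$ and $\rho_t^e$, and replaces $o_t$ by $|o_t|$. By minimality, $o_t$ does not change sign. Moreover
\[
\int_{z<t}(t-z)\,o_t\,dx=\int(t-z)\rho\,dx=tM .
\]
Hence $o_0=0$, while $o_t\ge0$ and $o_t\not\equiv0$ for $t>0$. At a point $x$ of the plane $z=t>0$,
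\[
U_z(x)=-\int_{z'<t}\frac{(t-z')\,o_t(x')}{|x-x'|^3}\,dx'<0 .\qedhere
\]
\end{proof}

\subsection{Absence of Mixing}
We now prove Theorem \ref{thm: main}(i), apart from the last property in Theorem \ref{thm: existence}. Define
\[
F(t,\sigma)=\sup_{y\in Y}\frac{t-\ell\sigma+\lambda(y)}{S}.
\]
This function is convex and Lipschitz on $\real^2$ and nonincreasing in $\sigma$. It increases in $t$ with slope between $1/S_2$ and $1/S_1$. By Lemma \ref{lem: EL}, $V\ge F(U,\sigma)$ almost everywhere, with equality where $\rho>0$. Since $V=0$ where $\rho=0$,
\begin{equation}\label{VF}
V=F(U,\sigma)_+ .
\end{equation}
So $V$ is locally Lipschitz off the axis. It is also continuous at the axis, because the equi-Lipschitz functions $F(\cdot,\sigma)_+$ decrease to a limit as $\sigma\to\infty$. From now on $\Omega$ is the open set $\{V>0\}$.

By Lemma \ref{lem: symmetry}, the map $(r,z)\mapsto(U,\sigma)$ is a $C^1$ diffeomorphism of the open quadrant $r,z>0$ onto its image. Hence $F$ is differentiable at $(U(x),\sigma(x))$ for almost every $x$. For $P$-almost every $(x,y)$, the label $y$ attains the supremum that defines $F(U(x),\sigma(x))$. Therefore
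\begin{equation}\label{labels}
\Big(\frac1S,-\frac\ell S\Big)=\nb F\big(U(x),\sigma(x)\big).
\end{equation}
Since $j\ge0$, the label is determined by $x$ and is even in $z$. {\it Thus $P=P_u$ for a state $u$} with $\vv=(j/r)\ee_\theta$. The velocity is bounded because $|\vv|^2=2\ell\sigma$. The density $\rho=(F_+^qF_t)(U,\sigma)$ is a nondecreasing function of $U$ for fixed $r$, so it is nonincreasing in $|z|$.

The chain rule, applied to \eqref{VF} and \eqref{labels}, gives \eqref{steady} almost everywhere in $\Omega$. Since $p$ is locally Lipschitz off the axis, the steady momentum equation holds there in the sense of distributions. The tensor $\rho\vv\otimes\vv+pI$ and the force $\rho\nb U$ are bounded. Cutting off a test function at distance $\delta$ from the axis therefore produces an error $O(\delta)$, and the equation holds in all of $\real^3$. The fluxes of mass, entropy and energy are azimuthal and axisymmetric, so they are divergence free.

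Finally, Lemma \ref{lem: EL} gives
\[
g(x,x')=\B(x,y(x'))-\lambda(y(x'))\ge0
\]
for almost every $x'\in\Omega$ and every $x$ off the axis. Adding the same inequality with $x$ and $x'$ exchanged, we get \eqref{monotone}.

\subsection{Regularity and Dependence on $z$}
The function $\lambda$ is concave in $(S,\ell)$. By Lemma \ref{lem: EL}, $(V(x),\sigma(x))$ is a supergradient of $\lambda$ at the label of $x$. So if $\nu$ is absolutely continuous,
\begin{equation}\label{gradlambda}
(V,\sigma)=\nb\lambda(S,\ell)\qquad\text{almost everywhere in }\Omega .
\end{equation}
The next two lemmas complete the proof of Theorem \ref{thm: main}(i). The first follows the partial regularity argument of \cite{FK}.

\begin{lemma}\label{lem: smooth}
Suppose that $\nu$ is carried by an open set $O$ on which it has a smooth positive density. Then $\rho,S,j$ are smooth on an open subset of $\Omega$ of full measure.
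\end{lemma}

\begin{proof}
Let $\Psi(\cdot,\sigma)$ be the inverse of $F(\cdot,\sigma)$, that is,
\[
\Psi(V,\sigma)=\inf_{y\in Y}\big(SV+\ell\sigma-\lambda(y)\big).
\]
Then $\Psi$ is concave, and $(S,\ell)=\nb\Psi(V,\sigma)$ almost everywhere in $\Omega$. The map $(r,z)\mapsto a=(V,\sigma)$ is a locally bi-Lipschitz homeomorphism of $\Omega\cap\{r,z>0\}$ onto an open set. Since $U_z=SV_z$, the mass of the star has density $m(a)=2\pi r^4V^q/|U_z|$ in these coordinates. This is positive and locally H\"older continuous. The map $\nb\Psi$ carries $m\,da$ to $\nu$, whose density in the variables $(S,\ell)$ we call $n$.

At almost every $a$, the function $\Psi$ is differentiable and its gradient lies in $O$. On a small disc $N$ about such a point, the superdifferential $\partial\Psi$ stays in a compact subset of $O$. The set of vectors that are supergradients at two different points is Lebesgue null. Hence $\nu(\partial\Psi(N'))=\int_{N'}m\,da$ for all Borel sets $N'\subset N$. Thus $-\Psi$ is an Alexandrov solution of
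\[
\det D^2\Psi=m/n(\nb\Psi)\qquad\text{in }N,
\]
and the right side lies between two positive constants. In two dimensions such a solution is strictly convex, by the theorem of Alexandrov and Heinz. By Caffarelli's theorems it is then locally $C^{1,\alpha}$, and it is locally $C^{2,\alpha}$ because the right side is now H\"older continuous. See \cite{Figalli} for these results.

If $\Psi\in C^{k,\alpha}$ locally, with $k\ge2$, then the same holds for $F$. The equation $-\Delta U=4\pi(F^qF_t)(U,\sigma)$ gives $U\in C^{k+1,\alpha}$, so $m\in C^{k,\alpha}$. The Schauder estimates then give $\Psi\in C^{k+1,\alpha}$, and the lemma follows by induction.
\end{proof}

\begin{lemma}
If in addition $O$ is a rectangle, then $j$ is not a function of $r$ alone.
\end{lemma}

\begin{proof}
Suppose that $j=j(r)$. In \eqref{monotone} let $x$ and $x'$ approach $\partial\Omega$ along vertical lines, so that $V(x),V(x')\to0$. This shows that $j$ is nondecreasing in $r$. The law of $j$ has no atoms, so $r$ is in turn a function of $j$ almost everywhere. By \eqref{gradlambda}, $\partial_\ell\lambda$ depends only on $\ell$ in the rectangle. Hence $\lambda=\lambda_1(S)+\lambda_2(\ell)$ there, and $V=\lambda_1'(S)$.

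Let $R_e=\sup_\Omega r$. The gas in $\{r>R_e-\delta\}$ is the gas whose $j$ exceeds some threshold. Since $O$ is a rectangle, it takes the whole range of values of $S$. So the supremum of $V$ over $\{r>R_e-\delta\}$ equals $\max V$ for every $\delta>0$. But $V$ is uniformly continuous and vanishes for $r\ge R_e$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Convergence of Minimizing Sequences and Uniqueness}\label{sec: convergence}

In this section $\g>\frac43$, so that $2\theta<\g$ in \eqref{HLS}. Consequently $I(\nu)$ is finite, and $\K$ is bounded on every family of mixed states whose mass and energy are bounded above.

\subsection{The Least Energy}

\begin{lemma}\label{lem: I}
For finite measures on $Y$ we have:
\begin{enumerate}[(i)]
\item $I(\nu)<0$ if $\nu\ne0$;
\item $I(\nu+\nu')\le I(\nu)+I(\nu')$;
\item $I(\nu)\le\liminf I(\nu_n)$ if $\nu_n\to\nu$, and $I(\nu_n)\to I(\nu)$ if the convergence is in total variation.
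\end{enumerate}
\end{lemma}

\begin{proof}
For (i), spread all the labels uniformly over the dilate $R\T$ of a solid torus away from the axis. The energy is at most $CR^{-2}+CR^{-3(\g-1)}-cR^{-1}$, which is negative for large $R$. For (ii), add two mixed states after moving one of them far along the axis. The first part of (iii) follows from Lemma \ref{lem: relabel}. For the second, take any $P\in\M(\nu)$, keep the fraction of it that has distribution $\min(\nu,\nu_n)$, and spread the rest of $\nu_n$ over $\T$. The energy of the result tends to $\E(P)$.
\end{proof}

\subsection{Compactness}

\begin{proof}[\bf Proof of Theorem \ref{thm: main}(ii)]
We have already noted that $\K(P_n)$ is bounded.

\medskip
\noindent{\it Step 1: a nonzero limit.} Since $I(\nu)<0$, we have $D(\rho_n)\ge c>0$ for large $n$. Splitting the kernel at the distances $\delta$ and $R$ gives
\[
D(\rho_n)\le o_\delta(1)+\frac C\delta\sup_x\int_{B(x,R)}\rho_n\,dx'+\frac CR .
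\]
By Young's inequality and the bound in $L^1\cap L^\g$, the first term tends to zero with $\delta$, uniformly in $n$. Hence, for some $R$, there are balls $B(x_n,R)$ whose mass is bounded below. By axisymmetry, $x_n$ stays within a bounded distance of the axis. After vertical translations, a subsequence of $P_n$ converges vaguely to a mixed state $P^1\ne0$, whose distribution $\nu^1$ satisfies $\nu^1\le\nu$.

\medskip
\noindent{\it Step 2: splitting.} Choose $R_n\to\infty$ so slowly that the restriction $P_n^1$ of $P_n$ to $|x|<R_n$ converges to $P^1$. The distributions of $P_n'=P_n-P_n^1$ converge to $\nu-\nu^1$. The densities $\rho_n^1$ are tight, while $\rho_n'$ vanishes for $|x|<R_n$. So $D(\rho_n^1,\rho_n')\to0$ by \eqref{HLS}, and
\[
\E(P^1)+\limsup\E(P_n')\le I(\nu)\le I(\nu^1)+I(\nu-\nu^1).
\]
On the other hand, $\E(P^1)\ge I(\nu^1)$, and $\liminf\E(P_n')\ge I(\nu-\nu^1)$ by Lemma \ref{lem: I}. Therefore $P^1$ is a minimizer for $\nu^1$, and
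\[
\E(P_n')\to I(\nu-\nu^1),\qquad I(\nu)=I(\nu^1)+I(\nu-\nu^1).
\]

\medskip
\noindent{\it Step 3: no mass is lost.} Suppose that $\nu^1\ne\nu$. Steps 1 and 2 then apply to $P_n'$. They give a minimizer $P^2$ for some $\nu^2\ne0$ with
\[
I(\nu)=I(\nu^1)+I(\nu^2)+I(\nu-\nu^1-\nu^2).
\]
By Lemma \ref{lem: support}, $P^1$ and $P^2$ have compact support. Translate $P^2$ so that the supports are disjoint. Then
\[
I(\nu^1+\nu^2)\le\E(P^1+P^2)=I(\nu^1)+I(\nu^2)-D(\rho^1,\rho^2)<I(\nu^1)+I(\nu^2).
\]
These two relations contradict Lemma \ref{lem: I}(ii). Hence $\nu^1=\nu$ and $P_n\to P^1$.
\end{proof}

\subsection{Generic Uniqueness}
The idea is that the derivative of $I$ with respect to the labels, when it exists, determines the star.

\begin{proof}[\bf Proof of Theorem \ref{thm: stability}(ii)]
For $0\ne\nu\in L^1(Y_0)$, $\nu\ge0$, consider the diameter of the set of ground states, measured by $d$ modulo translations. By Lemma \ref{lem: I}(iii), Theorem \ref{thm: main} and Lemma \ref{lem: strong}, it is an upper semicontinuous function of $\nu$. Its zero set is therefore a $G_\delta$. To show that this set is dense, it suffices to approximate a nonzero continuous density $\nu$ supported in the interior of $Y_0$.

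For $\varphi=(\varphi_1,\varphi_2)$ in a small ball of $H^3(\real^2;\real^2)\subset C^1$, define
\[
\Theta_\varphi(S,j)=\big((1+\varphi_1(S,j))\,S,\ (1+\varphi_2(S,j))^{1/2}j\big).
\]
This is a diffeomorphism of $Y_0$ onto its image. It carries $\nu$ to a density $\nu_\varphi\in L^1(Y_0)$, and $\nu_\varphi\to\nu$ in $L^1$ as $\varphi\to0$. For $P\in\M(\nu)$, let $\E_\varphi(P)$ be the energy of $P$ after its labels are changed by $\Theta_\varphi$. Then
\[
I(\nu_\varphi)=\inf\{\E_\varphi(P):P\in\M(\nu),\ \K(P)\le C\}
\]
for a constant $C$ independent of $\varphi$. The gravitational part of $\E_\varphi(P)$ does not depend on $\varphi$, and the rotational part is affine. The second derivative of the internal energy in a direction $\psi$ is at most $C\|\psi\|_\infty^2\K(P)$. Hence $I(\nu_\varphi)-C\|\varphi\|_{H^3}^2$ is an infimum of concave functions. It is bounded, so it is continuous. By Mazur's theorem, a continuous concave function on an open convex subset of a separable Banach space is G\^ateaux differentiable on a dense set. We show that $\nu_\varphi$ has a unique ground state at each such point $\varphi$.

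Let $P\in\M(\nu)$ minimize $\E_\varphi$, and let $V$ belong to the corresponding ground state for $\nu_\varphi$. The function $\varphi'\mapsto\E_{\varphi'}(P)-I(\nu_{\varphi'})$ is nonnegative and vanishes at $\varphi$. So for every $\psi\in H^3$,
\[
\frac d{dt}I(\nu_{\varphi+t\psi})\Big|_{t=0}=\int\big(SV(x)\psi_1(y)+\ell\sigma(x)\psi_2(y)\big)\,dP(x,y).
\]
By \eqref{gradlambda}, $V$ and $\sigma$ are functions of the label $P$-almost everywhere. The last identity determines these functions. So all ground states for $\nu_\varphi$ give $(S,V,r)$ the same joint law under $\rho\,dx$. Since $\rho=V^q/S$, they give the same volume to each set $\{r_1<r<r_2,\ \rho>t\}$ with $t>0$. After translation $\rho$ is even and nonincreasing in $|z|$, so these volumes determine $\rho$. Then $p_z=\rho U_z$ determines $V$ and $S$, and \eqref{steady} determines $j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
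\section{Coercivity near a Regular Star}\label{sec: coercivity}

In this section $\frac65<\g<2$, so that $q>1$. The letters $\rho,w,V,S,\ell,U$ refer to a fixed regular star, with distribution $\nu$ and mixed state $\bar P$. Note that $\rho\in C^1_c(\real^3)$. By \eqref{regular}, $S$ is a Lipschitz function of $X=(r,z^2)$ on $\overline B$. We write $\Omega^\circ=\Omega\cap\{rz\ne0\}$ and $\Omega^+=\Omega\cap\{r,z>0\}$.

\subsection{The Solberg-H\o iland Form}
The curl of \eqref{steady} says that the bilinear form
\[
H(\xi,\zeta)=-(\xi\cdot\nb S)(\zeta\cdot\nb V)-(\xi\cdot\nb\ell)(\zeta\cdot\nb\sigma)
\]
is symmetric. The rotational part of $H(\xi)$ equals $4\om^2\xi_r^2+r\xi_r\,\xi\cdot\nb\om^2$. So \eqref{regular} gives $|H(\xi)|\le C(\xi_r^2+z^2\xi_z^2)$. For $x\in\Omega$, equation \eqref{steady} also gives
\begin{equation}\label{gradg}
\nb_xg(x,x')=(S(x')-S(x))\nb V(x)+(\ell(x')-\ell(x))\nb\sigma(x).
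\end{equation}
Hence, locally uniformly in $\Omega$ off the axis,
\begin{equation}\label{Taylor}
g(x,x')=\tfrac12H(\xi)+o(|\xi|^2),\qquad\xi=(r-r')\ee_r+(z-z')\ee_z .
\end{equation}
In particular \eqref{SH} implies \eqref{SHloc}.

Assume \eqref{SHloc}. Then $-S_zV_z=H(\ee_z)\ge cz^2$, so $|V_z|\ge c|z|$ by \eqref{regular}. Since $V$ vanishes at the top of each maximal vertical segment of $\Omega^+$,
\begin{equation}\label{signs}
V_z\le-cz,\qquad S_z>0,\qquad\rho_z<0\qquad\text{in }\Omega^+ .
\end{equation}
Moreover $H(\xi,\ee_z)=-V_z\,\xi\cdot\nb S$. The Cauchy-Schwarz inequality for $H$ gives
\begin{equation}\label{CS}
(\xi\cdot\nb S)^2\le|S_z/V_z|\,H(\xi).
\end{equation}

\subsection{Displacements of Finite Energy}
We continue to assume \eqref{SHloc}. For a function $h$ and a meridional field $\xi$ on $\Omega$, both extended by zero, define
\begin{equation}\label{pair}
\A(h,\xi)=\int_\Omega\Big(\frac{h^2}b+\rho H(\xi)\Big)dx,\qquad f=\frac{h+\rho\,\xi\cdot\nb S}S .
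\end{equation}
Then $\|f\|_2^2\le C\A(h,\xi)$. If $\xi\in\X$ and $h=-\nb\cdot(w\xi)$, we have $\A(h,\xi)=A(\xi)$ and $f=-\nb\cdot(\rho\xi)$. In general, finiteness of $\A$ does not make $\xi_z$ integrable near the equator. The next lemma shows that $\Lambda$ still controls these singular displacements.

\begin{lemma}\label{lem: even}
Suppose that $\A(h,\xi)<\infty$, that $h$ and $\xi_r$ are even and $\xi_z$ is odd in $z$, and that
\begin{equation}\label{continuity}
\int h\phi\,dx=\int w\,\xi\cdot\nb\phi\,dx\qquad\text{for all }\phi\in C_c^\infty(\real^3)\text{ even in }z.
\end{equation}
Then $D(f)\le\Lambda\A(h,\xi)$.
\end{lemma}

\begin{proof}
By averaging over rotations, \eqref{continuity} also holds for even $\phi$ that are not axisymmetric. Put $J=w\xi$. Then $\A$ is equivalent to the square of the norm
\[
\|(h,J)\|=\Big(\int_\Omega\frac{h^2}b+\frac{J_r^2+z^2J_z^2}w\,dx\Big)^{1/2}.
\]
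It suffices to approximate $(h,J)$ in this norm by pairs $(-\nb\cdot J',J')$, where $J'\in C_c^\infty(\Omega)$ has the same symmetries. Each of the following operations preserves \eqref{continuity} and the symmetries.

First replace the pair by $(\tau^{-1}h(x/\tau),J(x/\tau))$ with $\tau<1$. By \eqref{regular}, its support is a compact subset of $\Omega$, and the weights $1/b$ and $1/w$ increase along rays. So these dilations are uniformly bounded in our norm as $\tau\uparrow1$. They converge to the identity on $C_c(\Omega)$, which is dense, and hence they converge strongly. From now on the weights $1/b$ and $1/w$ play no role.

Next mollify in $(x_1,x_2)$ only, with a radial kernel. This commutes with multiplication by $z$, so it converges in our norm. After this step $k=h+\partial_1J_1+\partial_2J_2$ belongs to $L^2$ and is even. Identity \eqref{continuity} reads $\int J_z\phi_z\,dx=\int k\phi\,dx$ for even $\phi$. Every odd test function is such a $\phi_z$. Therefore $J_z=-\int_0^zk\,dz'$, and so $J_z\in L^2$.

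Now $J\in L^2$ has compact support in $\Omega$ and $\nb\cdot J=-h\in L^2$. Mollification in all three variables completes the proof.
\end{proof}

\begin{lemma}\label{lem: odd}
Suppose that $\A(h,\xi)<\infty$ and that $f$ is odd in $z$. Then $D(f)\le\A(h,\xi)$, with equality only if $f$ is a multiple of $\rho_z$.
\end{lemma}

\begin{proof}
We have $S\rho_z=bV_z-\rho S_z$ and $U_z=SV_z$. By \eqref{CS} and the Cauchy-Schwarz inequality,
\[
f^2\le\frac{b+\rho|S_z/V_z|}{S^2}\Big(\frac{h^2}b+\rho H(\xi)\Big)=\frac{\rho_z}{U_z}\Big(\frac{h^2}b+\rho H(\xi)\Big).
\]
Let $k(x,x')=|x-x'|^{-1}-|x^0-x'|^{-1}$, where $x^0$ is the mirror image of $x$ in the equatorial plane. This kernel is positive for $z,z'>0$. The function $\psi=-\rho_z$ is positive in $\Omega^+$, and
\begin{equation}\label{Uz}
-U_z(x)=\int_{\Omega^+}k(x,x')\psi(x')\,dx'\qquad(z>0).
\end{equation}
Writing $f'=f(x')$ and $\psi'=\psi(x')$, we use $2ff'\le f^2\psi'/\psi+f'^2\psi/\psi'$ to get
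\[
D(f)=2\iint_{\Omega^+\times\Omega^+}kff'\,dx\,dx'\le\int_\Omega f^2\,\frac{U_z}{\rho_z}\,dx\le\A(h,\xi).
\]
Equality forces $f/\psi$ to be constant.
\end{proof}

In particular, under \eqref{SHloc} we have $W\ge0$ on all of $\X$ if and only if $\Lambda\le1$.

\subsection{The Nonlinear Estimate}
Let $P\in\M(\nu)$, with densities $\rho_P$ and $w_P$. Since $P$ and $\bar P$ have the same $Y$-marginal, we may glue them along it. This gives a measure $\Pi$ on $\real^3\times\Omega$, invariant under rotations of $x$, under which $x'$ has law $\rho\,dx'$ and $(x,S(x'),j(x'))$ has law $P$. We think of $x'$ as the original position of the gas now at $x$. Expanding the internal and gravitational energies about the star, we find the exact identity
\begin{equation}\label{identity}
\E(P)-\E(\bar P)=\int g\,d\Pi+\int G(w_P,w)\,dx-\frac12D(\rho_P-\rho),
\end{equation}
where $G(a,w)=(a^\g-w^\g)/\g-w^{\g-1}(a-w)$. Since $w$ is bounded and $\g<2$,
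\begin{equation}\label{Gbound}
G(a,w)\ge c\min(|a-w|^2,|a-w|^\g),\qquad G(a,0)=a^\g/\g .
\end{equation}
Define $\dd(\rho')=\inf_{t\in\real}D\big(\rho'-\rho(\cdot-t\ee_z)\big)^{1/2}$.

\begin{prop}\label{prop: coercive}
Assume \eqref{SH} and $\Lambda<1$. There are $c,\ep_0>0$ such that every $P\in\M(\nu)$ with $\dd(\rho_P)\le\ep_0$ satisfies
\[
\E(P)-\E(\bar P)\ge c\,\dd(\rho_P)^2 .
\]
\end{prop}

\begin{proof}
The infimum defining $\dd$ is attained when $\dd^2<D(\rho)$. So the case $\dd=0$ follows from \eqref{identity}. If the proposition fails, there are $P_n\in\M(\nu)$ with $0<\ep_n=\dd(\rho_n)\to0$ and $\E(P_n)-\E(\bar P)\le o(\ep_n^2)$. Translate $P_n$ so that the infimum is attained at $t=0$, and put
\[
f_n=(\rho_n-\rho)/\ep_n,\qquad h_n=(w_n-w)/\ep_n .
\]
Then $D(f_n)=1$ and $D(f_n,\rho_z)=0$. By \eqref{identity},
\begin{equation}\label{budget}
\int g\,d\Pi_n+\int G(w_n,w)\,dx\le\big(\tfrac12+o(1)\big)\ep_n^2 .
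\end{equation}

\noindent{\it Step 1: limits of the densities.} By \eqref{Gbound} and \eqref{budget}, $h_n$ is bounded in $L^\g$. Outside $\Omega$, both $h_n$ and $f_n$ are $O(\ep_n^{2/\g-1})$ in $L^\g$. By \eqref{SH}, the mass of $\rho_n$ outside $B$ is $O(\ep_n^2)$, so $f_n\to0$ in $L^1(\real^3\setminus B)$.

In $\Omega$, the function $S\rho_n-w_n=\ep_n(Sf_n-h_n)$ is the density of the $x$-marginal of $(S(x)-S(x'))\Pi_n$. For $x,x'\in\Omega$ we have $|S(x)-S(x')|^2\le Cg(x,x')$. So the Cauchy-Schwarz inequality gives
\[
\int_{\Omega\cap\{\rho_n>0\}}\frac{(Sf_n-h_n)^2}{\rho_n}\,dx\le C .
\]
This bounds $f_n$ in $L^\g$ on $\Omega\cap\{\rho_n\le C_0\}$. If $C_0$ is large, then on $\{\rho_n>C_0\}$ we have $|f_n|\le C|h_n|$, because $w_n\ge S_1\rho_n$. Thus $f_n$ is bounded in $L^\g$, and $\rho_n\to\rho$ in $L^1$. Along a subsequence, $f_n\wto f$ and $h_n\wto h$ in $L^\g$. Both limits vanish outside $\Omega$, and \eqref{Dcompact} gives
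\begin{equation}\label{normal}
D(f)=1,\qquad D(f,\rho_z)=0 .
\end{equation}

\noindent{\it Step 2: the limiting displacement.} Let $Z_n=(X-X')/\ep_n$ if $|X-X'|\le\sqrt{\ep_n}$, and $Z_n=0$ otherwise. By \eqref{SH} and \eqref{budget},
\begin{equation}\label{Zbounds}
\int|Z_n|^2d\Pi_n\le C,\qquad\int_{|X-X'|>\sqrt{\ep_n}}\min(1,|X-X'|)\,d\Pi_n\le C\ep_n^{3/2}.
\end{equation}
For large $n$, the $x$-marginal of $Z_n\Pi_n$ is supported in $\overline B$, and its integral against a continuous $\phi$ is at most $C\|\phi\|_{L^2(\rho_ndx)}$. So a subsequence converges to $\rho\eta\,dx$ for some $\eta\in L^2(\rho\,dx;\real^2)$. Set
\[
\xi=\eta_1\ee_r+\frac{\eta_2}{2z}\ee_z ,
\]
and define $\xi_n(x,x')$ from $Z_n$ by the same formula. For $\phi\in C_c(\Omega^\circ)$,
\[
\int\phi\,(Sf_n-h_n)\,dx=\frac1{\ep_n}\int\phi(x)\big(S(x)-S(x')\big)d\Pi_n\to\int\phi\rho\,\xi\cdot\nb S\,dx .
\]
Here we used \eqref{Zbounds} and the fact that $S$ is a $C^1$ function of $X$ in $\Omega^\circ$. So $f$ is given by \eqref{pair}. Next let $\phi\in C_c^\infty(\real^3)$ be even in $z$. Then $\phi$ is a smooth function of $X$, by Whitney's theorem on even functions. Using \eqref{Zbounds} and the Lipschitz bound on $S$,
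\[
\int\phi h_n\,dx=\frac1{\ep_n}\int S(x')\big(\phi(x)-\phi(x')\big)d\Pi_n\to\int w\,\xi\cdot\nb\phi\,dx .
\]
This is \eqref{continuity}.

\medskip
\noindent{\it Step 3: lower bounds.} Let $\phi\in C_c(\Omega)$. Young's inequality
\[
\frac{w_n^\g}\g\ge(V+\ep_n\phi)w_n-\frac{(V+\ep_n\phi)^{q+1}}{q+1}
\]
gives $G(w_n,w)\ge\ep_n^2(\phi h_n-\frac12b\phi^2-o(1))$ on the support of $\phi$. Letting $n\to\infty$ and taking the supremum over $\phi$, we get
\[
\liminf\ep_n^{-2}\int G(w_n,w)\,dx\ge\frac12\int_\Omega\frac{h^2}b\,dx .
\]
Now let $\zeta$ be a continuous meridional field with compact support in $\Omega^\circ$. The function $g$ depends only on $X$ and $X'$. So for $x$ in the support of $\zeta$, \eqref{Taylor} and $g\ge0$ give
\[
\ep_n^{-2}g\ge\tfrac12H(\xi_n)-o(1)|Z_n|^2\ge H(\xi_n,\zeta)-\tfrac12H(\zeta)-o(1)|Z_n|^2 .
\]
Integrating, letting $n\to\infty$ and taking the supremum over $\zeta$, we get
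\[
\liminf\ep_n^{-2}\int g\,d\Pi_n\ge\frac12\int\rho H(\xi)\,dx .
\]
By \eqref{budget}, it follows that $\A(h,\xi)\le1$.

\medskip
\noindent{\it Step 4: conclusion.} Split $h$, $\eta$ and $f$ into even and odd parts in $z$. When $H(\xi)$ and $\xi\cdot\nb S$ are written in terms of $\eta$, their coefficients are even. Hence $\A(h,\xi)=\A_e+\A_o$, and the formula for $f$ in \eqref{pair} holds for each part. The even part satisfies \eqref{continuity}. By Lemmas \ref{lem: even} and \ref{lem: odd},
\[
1=D(f_e)+D(f_o)\le\Lambda\A_e+\A_o\le1-(1-\Lambda)\A_e .
\]
Thus $\A_e=0$ and $f_e=0$, and equality holds in Lemma \ref{lem: odd}. So $f$ is a multiple of $\rho_z$, which contradicts \eqref{normal}.
\end{proof}

\subsection{Stability and Instability}

\begin{proof}[\bf Proof of Theorem \ref{thm: criterion}]
(i) Let $\G$ be the set of vertical translates of the star. Let $u_n(t)$ be admissible solutions whose initial labels lie in $Y$ and whose initial states converge to the star. We claim that for any times $t_n$,
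\begin{equation}\label{claim}
\dd(\rho_n(t_n))\le\ep_0/2\quad\Longrightarrow\quad\dd(\rho_n(t_n))\to0\ \text{ and }\ d(u_n(t_n),\G)\to0 .
\end{equation}
Take $P_n\in\M(\nu_{u_n(0)})$ below $u_n(t_n)$, by Lemma \ref{lem: production}. Then $\limsup\E(P_n)\le\E(\bar P)$. Since $D(\rho_n(t_n))$ is bounded, so is $\K(P_n)$. Apply Proposition \ref{prop: coercive} to the mixed states $P_n'\in\M(\nu)$ of Lemma \ref{lem: relabel}. It gives $\dd(\rho_n')\to0$, and hence $\dd(\rho_n(t_n))\to0$.

After translations, $\rho_n(t_n)\to\rho$ in the sense of distributions. The masses converge too, so $P_n$ is tight. Any limit point $P$ belongs to $\M(\nu)$, has density $\rho$ and satisfies $\E(P)\le\E(\bar P)$. By \eqref{identity} and \eqref{SH}, $X=X'$ holds $\Pi$-almost everywhere. The labels of the star are functions of $X$, so $P=\bar P$. Lemma \ref{lem: strong} now proves \eqref{claim}.

By (A3), conservation of mass and \eqref{Dcompact}, the function $\dd(\rho_n(t))$ is continuous in $t$. It tends to zero at $t=0$ as $n\to\infty$. By \eqref{claim}, applied along subsequences, it cannot take the value $\ep_0/2$ when $n$ is large. So \eqref{claim} applies to all choices of $t_n$, and $\sup_td(u_n(t),\G)\to0$.

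(ii) If $\Lambda>1$, then $W$ takes a negative value by definition. Suppose instead that $H(\xi_0)<0$ on a small disc of the $(r,z)$ half-plane, and let $\chi\ne0$ be a smooth function supported there. Choose $k\in\real^2$ with $k^\perp=\xi_0$, and define $\xi_n\in\X$ by
\[
w\xi_n=\frac1{nr}\nb^\perp\big(\chi\sin(n\,k\cdot(r,z))\big).
\]
Then $\nb\cdot(w\xi_n)=0$, and $\nb\cdot(\rho\xi_n)=w\xi_n\cdot\nb(1/S)\wto0$ in $L^2$. By \eqref{Dcompact},
\[
W(\xi_n)\to\frac12\int\frac{\rho\chi^2}{r^2w^2}H(\xi_0)\,dx<0 .\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Slowly Rotating Stars}\label{sec: slow}

\subsection{From the Local to the Global Criterion}
The following lemma does not require slow rotation. Its second hypothesis says that no gas in the star has enough angular momentum to orbit outside it.

\begin{lemma}\label{lem: local to global}
Consider a regular star with equatorial radius $R_e$ that satisfies \eqref{SHloc}. Suppose that $-r^3V_r(r,0)$ is nondecreasing for $0<r<R_e$, and that
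\[
\inf_{r\ge R_e}\big(-r^3U_r(r,0)\big)>\sup_\Omega j^2 .
\]
Then \eqref{SH} holds.
\end{lemma}

\begin{proof}
We may take $z,z'\ge0$. By \eqref{signs}, the map $(r,z)\mapsto(V,\sigma)$ is a $C^1$ diffeomorphism of $\Omega^+$ onto the region
\[
\sigma>R_e^{-2},\qquad0<V<V(\sigma^{-1/2},0).
\]
The first hypothesis says that this region is convex. Given $x,x'\in\Omega^+$, let $x_t$ be the path from $x_0=x'$ to $x_1=x$ along which $V$ and $\sigma$ are affine in $t$. By \eqref{gradg}, the function $g(x_t,x')$ and its first derivative vanish at $t=0$, and its second derivative is $H(\dot x_t)$. By \eqref{SHloc} and \eqref{regular}, $H(\dot x_t)\ge c(\dot r_t^2+\dot V_t^2)$. A direct calculation with $r_t=\sigma_t^{-1/2}$ gives
\[
\int_0^1(1-t)\dot r_t^2\,dt=\frac{(r^2-r'^2)^2}{8r^2}\ge\frac{(r-r')^2}8 .
\]
Hence $g\ge c(|r-r'|^2+|V(x)-V(x')|^2)$. Since $V_r$ is bounded and $V_z\le-cz$, this gives $g\ge c|X-X'|^2$. By continuity, the bound holds for all $x\in\overline\Omega$ and $x'\in\Omega$ off the axis.

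Now let $x\notin\overline\Omega$. The kernel in \eqref{Uz} is at least $czz'$ on bounded sets. So $U_z<0$ for $z>0$, and $U_z\le-cz$ on bounded sets. If $r<R_e$, let $\bar x$ be the point of $\partial\Omega$ directly below $x$ with $\bar z\ge0$. Then
\[
g(x,x')-g(\bar x,x')=U(\bar x)-U(x).
\]
If $r\ge R_e$, let $\bar x=(R_e,0)$. Then
\[
g(x,x')-g(\bar x,x')=\int_{R_e}^r\frac{-t^3U_r(t,0)-j(x')^2}{t^3}\,dt+U(r,0)-U(r,z).
\]
In both cases the right side is at least $c\min(1,|X-\bar X|)$. Adding the bound for $g(\bar x,x')$ gives \eqref{SH}.
\end{proof}

\subsection{The Stars of Jang, Strauss and Wu}
Let $V^0$ be the Lane-Emden solution of radius $R^0$. Put $\rho^0=(V^0)_+^q$, $b^0=q(V^0)_+^{q-1}$ and $\delta=\kappa+|\mu|$. We use the following results of \cite{JSW}. They hold on a fixed ball $B\Supset B_{R^0}$, with $\om_0^2$ and $s_0$ cut off outside the star.
\begin{enumerate}[(a)]
\item (Theorems 2 and 3.) We have $V\to V^0$ in $C^2(\overline B)$ as $\delta\to0$, $\|S-1\|_{C^1}\le C\delta$, and $S_rV_z-S_zV_r=-\kappa r(\om_0^2)_z$.
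\item (Section 3.3.) We have $S=e^{\mu s_0(\tau)/\g}+\kappa\tilde S$, where $\tau(x)$ is defined by $V(\tau,0)=V(x)$. Moreover $\tau\le C|x|$, $|\nb\tau|\le C$ and $|\nb\tilde S|\le C|x|$.
\item (Lemma 4.3.) If $\phi\in C^{1,\beta}(\overline B)$ is even in $z$, $\phi-|\cdot|^{-1}*(b^0\phi)$ is constant and $\int b^0\phi\,dx=0$, then $\phi=0$.
\end{enumerate}

\begin{proof}[\bf Proof of Theorem \ref{thm: JSW}]
By (a) and the symmetries, $-V_r/r$ and $-V_z/z$ converge uniformly to $-(V^0)'(|x|)/|x|$, which lies between two positive constants. Since $s_0\in C^2$, (b) gives $|\nb S|\le C\delta|x|$. We use this bound directly where $|z|\ge r$, and insert it into the transport equation in (a) where $r\ge|z|$. The result is
\begin{equation}\label{Sz}
|S_z|\le C\delta|z| .
\end{equation}
So the star is regular.

(i) We first check the hypotheses of Lemma \ref{lem: local to global}. Let $m(r)$ be the mass of $\rho^0$ inside radius $r$. Then $-r^3V^0_r(r,0)=rm(r)$, whose derivative is at least $cr^3$. Replacing $V^0$ by $V$ changes this derivative by $o(1)r^3$. For $r\ge R_e$,
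\[
-U_r(r,0)=\int\frac{(r-x_1')\,\rho(x')}{|(r,0,0)-x'|^3}\,dx'\ge\frac c{r^2},
\]
because the integrand is nonnegative and the mass in $B_{R^0/2}$ is bounded below. Since $j^2\le C\kappa$, the lemma applies and gives \eqref{SH}.

It remains to show that $\Lambda<1$. For $\g>\frac43$, the density $\rho^0$ minimizes $\int\rho^\g/\g\,dx-\frac12D(\rho)$ among densities of the same mass \cite{AB,LY}. Its second variation gives
\[
D(h)\le\int_{B_{R^0}}\frac{h^2}{b^0}\,dx\qquad\text{if }h\text{ is supported in }\overline{B_{R^0}}\text{ and }\int h\,dx=0 .
\]
Among such $h$ that are even in $z$, the best constant in this inequality is attained, by compactness. If it were equal to $1$, a maximizer would have the form $h=b^0\phi$ with $\phi$ as in (c), so it would vanish. Hence the best constant is less than $1$. It is the norm of the operator $\psi\mapsto\sqrt{b^0}\,|\cdot|^{-1}*(\sqrt{b^0}\psi)$, compressed to the even functions in $L^2(B)$ that are orthogonal to $\sqrt{b^0}$. Since $b\to b^0$ uniformly, there is a $\Lambda_1<1$ such that for small $\delta$,
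\[
D(h)\le\Lambda_1\int_\Omega\frac{h^2}b\,dx\qquad\text{for even $h$ supported in $\Omega$ with }\int h\,dx=0 .
\]
Let $\xi$ be a field as in the definition of $\Lambda$. Put $h=-\nb\cdot(w\xi)$ and $f=-\nb\cdot(\rho\xi)$. By \eqref{pair}, \eqref{CS} and \eqref{Sz}, we have $\|f-h\|_2^2\le C\delta A(\xi)$. Therefore
\[
D(f)^{1/2}\le\big(\Lambda_1^{1/2}+C\delta^{1/2}\big)A(\xi)^{1/2}.
\]
So $\Lambda<1$ for small $\delta$, and Theorem \ref{thm: criterion}(i) applies. The smallness required of $\delta$ does not depend on the constant in \eqref{SHloc}.

(ii) If $H$ takes a negative value, we use Theorem \ref{thm: criterion}(ii). Let $\g<\frac43$, and let $W^0$ be the form $W$ of the Lane-Emden star. For $h=\nb\cdot(\rho^0x)$, a scaling calculation shows that $h/b^0-|\cdot|^{-1}*h$ equals $(3\g-4)V^0$ plus a constant in $B_{R^0}$. Hence
\[
\int_{B_{R^0}}\frac{h^2}{b^0}\,dx-D(h)=\frac{3(3\g-4)}{q+1}\int(V^0)_+^{q+1}dx<0 .
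\]
Cutting off the field $x$ in the layer $0<V^0<t$ changes $h$ by $O(t^{q/2})$ in $L^2(dx/b^0)$. So $W^0(\xi)<0$ for some radial field $\xi\in C_c^\infty(B_{R^0})$. By (a), $W(\xi)\to W^0(\xi)$ as $\delta\to0$.
\end{proof}

\begin{remark}\label{rem: example}
Suppose that $s_0'(r)\ge cr$, and that on $\overline{B_{R^0}}$
\[
Q:=r^{-3}\Big(\partial_r-\frac rz\,\partial_z\Big)(\om_0^2r^4)\ge c>0 .
\]
Thus the entropy increases outward, and the angular momentum increases from the poles to the equator on each sphere. Then \eqref{SHloc} holds for $0<\kappa\le c_0\mu$ when $c_0$ and $\mu$ are small. Indeed, the gradient of the first term of $S$ in (b) is $-a\nb V$ with $a\ge c\mu$, and $|\tilde S_z|\le C|z|$ as in \eqref{Sz}. Writing $t=\xi\cdot\nb V$ and eliminating $\xi_z$, we get
\[
H(\xi)\ge(c\mu-C\kappa)t^2-C\kappa|t\xi_r|+\kappa(Q-o(1))\xi_r^2 .
\]
This is positive definite, and $t^2+\xi_r^2$ is comparable to $\xi_r^2+z^2\xi_z^2$. For example, $s_0=r^2$ and $\om_0^2=1+(z/R^0)^2$ give nonlinearly stable baroclines for every $\frac43<\g<2$.
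\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} J. F. G. Auchmuty and R. Beals, Variational solutions of some nonlinear free boundary problems, \emph{Arch. Rational Mech. Anal.} 43 (1971).

\bibitem{Brenier} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991).

\bibitem{BS} F. Brock and A. Yu. Solynin, An approach to symmetrization via polarization, \emph{Trans. Amer. Math. Soc.} 352 (2000).

\bibitem{CY} G.-Q. G. Chen and D. Yuan, Relative entropy methods for rotating stars in the compressible Euler-Riesz equations, arXiv:2611.11059.

\bibitem{CM} M. Cullen and H. Maroofi, The fully compressible semi-geostrophic system from meteorology, \emph{Arch. Ration. Mech. Anal.} 167 (2003).

\bibitem{CS} M. Cullen and M. Sedjro, On a model of forced axisymmetric flows, \emph{SIAM J. Math. Anal.} 46 (2014).

\bibitem{EMBC} C. Egan, J. Methven, D. P. Bourne and M. J. P. Cullen, A definition of the background state of the atmosphere using optimal transport, arXiv:2504.11141.

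\bibitem{Figalli} A. Figalli, \emph{The Monge-Amp\`ere Equation and Its Applications}, European Mathematical Society, 2017.

\bibitem{FK} A. Figalli and Y.-H. Kim, Partial regularity of Brenier solutions of the Monge-Amp\`ere equation, \emph{Discrete Contin. Dyn. Syst.} 28 (2010).

\bibitem{Fjortoft} R. Fj\o rtoft, Application of integral theorems in deriving criteria of stability for laminar flows and for the baroclinic circular vortex, \emph{Geofys. Publ.} 17 (1950).

\bibitem{JSW} J. Jang, W. A. Strauss and Y. Wu, Existence of rotating stars with variable entropy, arXiv:2111.04634.

\bibitem{LMR} M. Lemou, F. M\'ehats and P. Rapha\"el, Orbital stability of spherical galactic models, \emph{Invent. Math.} 187 (2012).

\bibitem{LY} E. H. Lieb and H.-T. Yau, The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics, \emph{Comm. Math. Phys.} 112 (1987).

\bibitem{LW} Z. Lin and Y. Wang, Stability of rotating gaseous stars, arXiv:2209.00171.

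\bibitem{LWZ1} Z. Lin, Y. Wang and H. Zhu, Nonlinear stability of non-rotating gaseous stars, arXiv:2305.07088.

\bibitem{LWZ2} Z. Lin, Y. Wang and H. Zhu, Stability of non-isentropic gaseous stars, arXiv:2609.14250.

\bibitem{Lions} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 1, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984).

\bibitem{LS} T. Luo and J. Smoller, Existence and non-linear stability of rotating star solutions of the compressible Euler-Poisson equations, \emph{Arch. Ration. Mech. Anal.} 191 (2009).

\bibitem{LBO} D. Lynden-Bell and J. P. Ostriker, On the stability of differentially rotating bodies, \emph{Mon. Not. R. Astron. Soc.} 136 (1967).

\bibitem{Rein} G. Rein, Non-linear stability of gaseous stars, \emph{Arch. Ration. Mech. Anal.} 168 (2003).

\bibitem{SBN} G. J. Shutts, M. Booth and J. Norbury, A geometric model of balanced, axisymmetric flow with embedded penetrative convection, \emph{J. Atmos. Sci.} 45 (1988).

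\bibitem{SW} W. A. Strauss and Y. Wu, Rapidly rotating stars, \emph{Comm. Math. Phys.} 368 (2019).

\bibitem{Tassoul} J.-L. Tassoul, \emph{Theory of Rotating Stars}, Princeton University Press, 1978.

\bibitem{YFY} N. Yasutake, K. Fujisawa and S. Yamada, A novel formulation by Lagrangian variational principle for rotational equilibria: toward multi-dimensional stellar evolutions, \emph{Mon. Not. R. Astron. Soc.} 446 (2015), L56.

\bibitem{Yuan} Y. Yuan, Variational rotating solutions to non-isentropic Euler-Poisson equations with prescribed total mass, arXiv:1710.02915.

\end{thebibliography}

\end{document}
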